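# Long time stability of anti-de Sitter space for the Einstein vacuum equations with reflecting boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract** - We consider the Einstein vacuum equations with negative cosmological constant in dimension $3+1$, with the reflecting condition at conformal infinity. Perturbations of anti-de Sitter space of size $\varepsilon$ are expected to be able to collapse after a time of order $1/\varepsilon^2$. We prove, without any symmetry assumption, that smooth perturbations cannot do so earlier: the solution exists and remains $O(\varepsilon)$-close to anti-de Sitter space up to time $c/\varepsilon^2$. The linear spectrum is completely resonant, but the quadratic resonances cancel because free waves change sign after half a period. We show that this cancellation holds for the quasilinear problem without loss of derivatives.

**Contents**

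1. Introduction
2. Yang–Mills structure and radial gauge
3. Transparency and comparison with the free flow
4. Energy estimates

## 1 Introduction

In vacuum, with the cosmological constant set to $-3$, a four-dimensional spacetime metric $\hat g$ obeys
$$\mathrm{Ric}(\hat g)=-3\hat g. \tag{1.1}$$
Write the points of the round sphere $(\mathbb S^3,\gamma_0)$ as $p=(y,x)\in\mathbb R^3\times\mathbb R$, and let $S$ be the hemisphere $\{x\ge0\}$. Anti-de Sitter space (AdS) is the solution
$$\hat g_0=x^{-2}g_0,\qquad g_0=-dt^2+\gamma_0,$$
on the interior of $\mathbb R\times S$. Its conformal infinity $\{x=0\}$ is timelike, so a boundary condition is needed.

A *reflecting solution* is a manifold with boundary $M$, with a Lorentzian metric $g$ and a boundary defining function $\Omega$, both smooth up to $\partial M$, such that $\Omega^{-2}g$ solves (1.1) and $\partial M$ is locally conformally flat. This is the usual reflecting boundary condition [14, Section 4]. The pairs $(g,\Omega)$ and $(\lambda^2g,\lambda\Omega)$, with $\lambda>0$ smooth, describe the same solution.

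We prescribe the first and second fundamental forms of an initial slice as $(x^{-2}\gamma,x^{-1}k)$, where $\gamma,k$ are smooth on $S$ and
$$\|\gamma-\gamma_0\|_{C^N(S)}+\|k\|_{C^N(S)}\le\varepsilon. \tag{1.2}$$
We want to control the solution over times of order $1/\varepsilon^2$. Three difficulties arise.

(1). Linear waves do not decay, and all their frequencies are integers. An energy inequality $\mathcal E'\lesssim\varepsilon\mathcal E$ reaches only times $O(1/\varepsilon)$. Beyond that, infinitely many exact quadratic resonances must be shown to be harmless.

(2). The equations are quasilinear, so replacing the solution by a linear wave costs a derivative. Moreover, the boundary carries glancing rays, and reflection across it produces non-smooth coefficients.

(3). The gauge must be regular up to the boundary and must not drift over $1/\varepsilon^2$ periods.

### 1.1 Context

#### 1.1.1 The instability conjecture and its time scale

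In [7], Dafermos and Holzegel conjecture that AdS is unstable to black hole formation under reflecting conditions. In [3], Bizoń and Rostworowski study a spherically symmetric self-gravitating scalar field. They find secular terms at third order and observe numerically a collapse after a time proportional to $1/\varepsilon^2$. Dias, Horowitz and Santos [10], and Dias and Santos [11], find the same time scale for (1.1) by formal expansions.

Moschidis [21] proves instability for the spherically symmetric Einstein–massless Vlasov system, in a scale-invariant norm of low regularity. A recent discussion of the conjecture is in [19, Section 1.4.1]. For (1.1) without symmetry, Friedrich [13] proves local well-posedness. We know of no earlier proof that solutions survive until the predicted time.

Here, we prove that $1/\varepsilon^2$ is a lower bound for the time of instability.

#### 1.1.2 Resonances and transparency

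In [9], Dias, Horowitz, Marolf and Santos note that no second-order resonance appears in the computed examples, but are not able to exclude all of them. Particular sectors in higher dimensions are treated in [16, 20], and selection rules for scalar fields are given in [27].

The vanishing of interaction coefficients at resonances is the *transparency* property of Joly, Métivier and Rauch [18]. They use it to perform a normal form reduction in the sense of Shatah [24], and so to extend the existence time. For quasilinear equations without boundary, the resulting loss of derivatives can be avoided by working at the level of the energy. See Delort [8] and Hunter, Ifrim, Tataru and Wong [17].

Here, transparency comes from the isometry
$$z(t,y,x)=(t+\pi,-y,x). \tag{1.3}$$
Free waves refocus under $z$, as is classical [1], and the ones that we need are odd under it. Every $z$-invariant cubic expression in free waves therefore has zero mean over a period. Proposition 3.3 extends this cancellation to the highest derivatives of the nonlinear solution.

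#### 1.1.3 Conformal formulations

The tractor connection [2, 6] of a four-dimensional Einstein metric is regular at conformal infinity and is a Yang–Mills connection [15]. We write these equations in a radial (Fock–Schwinger) gauge and commute them with a version of the fundamental derivative of Čap and Gover [4]. High derivatives of the gauge potential then never enter the energy estimates. Related quadratic formulations of the Einstein equations are due to Reiterer and Trubowitz [23] and Nützi [22]. See also [28] for AdS with dissipative boundary conditions.

### 1.2 Description of the results

We call $(\gamma,k)$ *admissible* if the constraints of (1.1) hold, if $x^{-1}$ times the Weyl tensor is smooth on $S$, and if the corner conditions for a conformally flat boundary hold to all orders. These conditions hold on any spacelike slice that meets the boundary of a reflecting solution orthogonally, even if the solution is defined on one side of the slice only. Nontrivial admissible data are constructed by gluing in [5]. We use the following local result.

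**Theorem 1.1** (Friedrich [13]; see [14, Theorem 3.1 and Section 4]). *Admissible data are induced on $\{0\}\times S$ by a reflecting solution on $(-t_0,t_0)\times S$, for some $t_0>0$. The slice is orthogonal to the boundary. On each side of it, the solution is locally unique up to diffeomorphism.*

Let $q\in\mathbb R^3$, $|q|\le\pi/2$, be normal coordinates on $S$ centred at the pole. We write $|U(t)|_l$ for the maximum over $S$, at time $t$, of the $(t,q)$-derivatives of order at most $l$ of the components of $U$.

**Theorem 1.2.** *For every integer $m\ge5$ there are an integer $N$ and constants $\varepsilon_0,c,C>0$ such that the following holds for all admissible data satisfying (1.2) with $0<\varepsilon\le\varepsilon_0$.*

**i.** *The data are induced on $\{0\}\times S$ by a reflecting solution $(g,x)$ on $[0,c/\varepsilon^2]\times S$.*

**ii.** *For $0\le t\le c/\varepsilon^2$,*
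$$|g(t)-g_0|_m\le C\varepsilon. \tag{1.4}$$

**iii.** *For $n\in\mathbb N$ and $1\le t\le t+2\pi n\le c/\varepsilon^2$,*
$$|g(t+2\pi n)-g(t)|_m\le C(\varepsilon^2+n\varepsilon^3). \tag{1.5}$$

In the coordinates that we construct, the axis $\{q=0\}$ is a timelike geodesic with proper time $t$. By (1.4), the Weyl curvature remains $O(\varepsilon)$, and every point with $t\le c/\varepsilon^2-2$ can send a signal to infinity. Thus no singularity and no black hole forms in this region. By (1.5), the perturbation is periodic to leading order for times $o(1/\varepsilon^2)$. We do not prove that an instability occurs at time $1/\varepsilon^2$.

Section 2 reduces (1.1) to a hierarchy of Maxwell systems. Section 3 compares solutions of such systems with free waves. Section 4 shows that the energy changes by only $O(\varepsilon^4)$ per period, and concludes.

We end with some notation. We fix $s=m+4\ge9$. Implicit constants depend only on $m$, and $\delta_0$ is a small absolute constant. The norm $\|\cdot\|$ is the spatial $L^2$ norm, $\partial U$ stands for all first spacetime derivatives, and $*$ is the Hodge star of $g_0$. We set $\chi=|q|$, so that $x=\cos\chi$, and $R=q\cdot\partial_q=\chi\partial_\chi$. The reflection $x\mapsto-x$ of $\mathbb R\times\mathbb S^3$ is denoted by $r$.

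## 2 Yang–Mills structure and radial gauge

### 2.1 The tractor connection

We recall some facts from [2, 6]. Let $g$ have Schouten tensor $\mathsf P$. The tractor bundle is $\mathcal T=\mathbb R\oplus TM\oplus\mathbb R$, with the quadratic form $2fh+g(w,w)$ and the metric connection
$$D_v(f,w,h)=\big(vf-g(v,w),\ \nabla_vw+hv+f\mathsf P(v),\ vh-\mathsf P(v,w)\big).$$
Up to canonical isomorphism, these depend only on the conformal class. The null section $Z=(0,0,1)$ satisfies $g=\langle DZ,DZ\rangle$, and becomes $\lambda Z$ when $g$ becomes $\lambda^2g$. The curvature $\mathcal F$ of $D$ consists of the Weyl and Cotton tensors, and $\mathcal FZ=0$.

A reflecting solution has three further properties.

(a) The section $I=\big(\Omega,\nabla\Omega,(1-|\nabla\Omega|^2)/(2\Omega)\big)$ is smooth up to $\partial M$ and parallel. It satisfies $\langle I,I\rangle=1$ and $\langle I,Z\rangle=\Omega$.

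(b) $D$ solves the Yang–Mills equation [15, Proposition 4.6]. Indeed, for the metric $\hat g$ the curvature reduces to the Weyl tensor, which is trace free and divergence free, and the equation is conformally invariant.

(c) The pullback of $\mathcal F$ to $\partial M$ vanishes. Indeed, the Weyl tensor is $\Omega\mathsf W$ with $\mathsf W$ smooth, and by $\mathcal FI=0$ the Cotton tensor is, up to sign, the contraction of $\mathsf W$ with $\nabla\Omega$. The pullback thus reduces to the magnetic part of $\mathsf W$ relative to $\partial M$. This is the Cotton tensor of $\partial M$ [14, (3.6)], which is zero.

For AdS, $\mathcal T$ is the flat bundle $\mathbb R^{4,2}$, the first two directions being timelike. The sections $Z$ and $I$ are
$$Z_0=(\cos t,\sin t,y,x),\qquad I_0=(0,0,0,1).$$
Let $\mathfrak g\simeq\mathfrak{so}(3,2)$ be the stabilizer of $I_0$ in $\mathfrak{so}(4,2)$. For $\xi\in\mathfrak g$, define a conformal Killing field $K_\xi$ on $\mathbb R\times\mathbb S^3$ by
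$$dZ_0(K_\xi)=\xi Z_0\mod Z_0.$$
Then $[K_\xi,K_{\xi'}]=-K_{[\xi,\xi']}$. These fields span the tangent space where $x\ne0$. On $\{x=0\}$ they span the tangent space of that hypersurface. They are invariant under $z$ and $r$, because these maps act on $Z_0$ by $\pm\mathrm{diag}(1,\dots,1,-1)$, which commutes with $\mathfrak g$. We fix a basis $\xi_\beta$ of $\mathfrak g$, write $K_\beta=K_{\xi_\beta}$, and sum over repeated indices.

An *adapted frame* for a reflecting solution $(g,x)$ on $[0,T)\times S$ is a smooth field of isometries $e:\mathbb R^{4,2}\to\mathcal T$ with $eZ_0=Z$ and $eI_0=I$. Its connection form $A=e^{-1}De$ is $\mathfrak g$-valued. Since $e^{-1}DZ=dZ_0+AZ_0$, we have
$$g=\theta^*g_0,\qquad \theta v:=v+K_{A(v)}. \tag{2.1}$$
Here $\theta^*$ is the pointwise action of the endomorphism $\theta$ on covariant tensors. In particular $\theta$ is invertible. We define $\mathfrak g$-valued forms $B$ and $F$ by
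$$\theta^*B=A,\qquad\theta^*F=dA+\tfrac12[A\wedge A].$$
Then
$$\theta^{-1}=1-b,\qquad b:=B^\beta\otimes K_\beta,\qquad F^\beta\otimes K_\beta=0. \tag{2.2}$$
The last identity follows from $\mathcal FZ=0$.

### 2.2 The hierarchy of Maxwell systems

For a form $U$ with values in a finite-dimensional representation $(\mathbb V,\rho)$ of $\mathfrak g$, set
$$\mathbb L_\xi U=L_{K_\xi}U-\rho(\xi)U,\qquad \hat DU=(\theta^*)^{-1}\big(d+\rho(A)\wedge\big)\theta^*U,$$
where $L$ is the Lie derivative. Then $\hat D^2=\rho(F)\wedge$. The Bianchi identity, (b) and (2.1) give
$$\hat DF=0,\qquad\hat D{*F}=0. \tag{2.3}$$
By (c), the pullback of $F$ to the boundary vanishes, since $\theta$ preserves the tangent space of the boundary.

**Lemma 2.1.** *We have $\hat D=d-B^\beta\wedge\mathbb L_\beta$.*

*Proof.* It suffices to show that the graded derivations $\tilde d=(\theta^*)^{-1}d\,\theta^*$ and $d-B^\beta\wedge L_{K_\beta}$ agree on functions $f$ and on their differentials. By (2.2), $\tilde df=df-B^\beta K_\beta f$. Apply $\tilde d$ to this identity, and use $\tilde d^2=0$ and $F=\tilde dB+\frac12[B\wedge B]$:
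$$\begin{aligned}\tilde d(df)&=(\tilde dB^\beta)K_\beta f+B^\beta\wedge B^{\beta'}K_{\beta'}K_\beta f-B^\beta\wedge dK_\beta f\\&=F^\beta K_\beta f-B^\beta\wedge L_{K_\beta}df.\end{aligned}$$
The first term vanishes by (2.2). ∎

We define a form $\mathcal DU$ of the same degree as $U$, with values in $\mathrm{Hom}(\mathfrak g,\mathbb V)$, by
$$(\mathcal DU)(\xi)=\mathbb L_\xi U-B^\beta(K_\xi)\,\mathbb L_\beta U. \tag{2.4}$$
Our unknowns are the two-forms $F_j=\mathcal D^jF$. We fix a Euclidean norm on each of their target spaces.

**Proposition 2.2.** *For every $j$, the pullback of $F_j$ to the boundary vanishes, and*
$$\hat DF_j=\sum_{i+i'=j-1}Q_{ii'}(F_i,F_{i'}),\qquad\hat D{*F_j}=\sum_{i+i'=j-1}Q_{ii'}(F_i,*F_{i'}). \tag{2.5}$$
*The $Q_{ii'}$ are fixed smooth pointwise bilinear maps that commute with $z^*$.*

*Proof.* The $K_\xi$ are conformal and tangent to the boundary. Hence $\mathcal D$ commutes with $*$ on two-forms and preserves the boundary condition.

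Define $(\iota U)(\xi)=\iota_{K_\xi}U$. The bracket relation for the $K_\xi$ shows that $\iota$ commutes with each $\mathbb L_\beta$. Lemma 2.1 and Cartan's formula then give
$$(\hat D\iota U+\iota\hat DU)(\xi)=L_{K_\xi}U-B^\beta(K_\xi)\mathbb L_\beta U=(\mathcal DU)(\xi)+\rho(\xi)U.$$
The map $U\mapsto\rho(\cdot)U$ is constant and equivariant, so it commutes with $\hat D$. Therefore
$$[\hat D,\mathcal D]U=\hat D^2\iota U-\iota\hat D^2U=:Q(F,U).$$
The bilinear map $Q$ is built from wedge products, $\iota$ and constant equivariant maps. Every such map commutes with $z^*$. It also obeys the Leibniz rule for $\mathbb L_\beta$, hence for $\mathcal D$ by (2.4), and the resulting terms are of the same kind. Now (2.5) follows from (2.3) by induction. ∎

### 2.3 The radial gauge

**The initial frame.** We may assume that $\partial_\chi$ is $\gamma$-orthogonal to $\partial S$. This is achieved by a diffeomorphism of $S$ that preserves $x$, is supported near $\partial S$, and is $O(\varepsilon)$-close to the identity. It does not affect (1.4) or (1.5).

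Take the solution of Theorem 1.1, and let $\nu$ be the unit normal of the initial slice. Since $\nu\Omega=0$ on $\partial S$, we can rescale so that $\Omega=x$ and $\nu\Omega=0$ on $S$. Then $g$ induces $(\gamma,k)$. We identify $TM|_S$ with $\mathbb R\nu\oplus TS$.

The Gauss–Codazzi equations express the Weyl tensor through the data. The equation $D_vI=0$ does the same for $\mathsf P(v,\cdot)$, $v\in TS$, and $\mathcal FI=0$ does so for the Cotton tensor. Consequently, along $S$, the tractor metric, $I$, $\mathcal F$ and the tangential coefficients of $D$ are each a fixed negative power of $x$ times a smooth function of the 2-jet of the data. They are all smooth on $S$, and a division by $x$ with smooth quotient costs one derivative. For $N$ large, they therefore differ from their AdS values by $O(\varepsilon)$ in $C^{s+2}(S)$.

The pairs $(Z,I)$ and $(Z_0,I_0)$ are linearly independent and have the same Gram matrix. The orthogonal group acts transitively on such pairs. The implicit function theorem thus gives an adapted frame $e$ along $S$ that is $O(\varepsilon)$-close in $C^{s+2}$ to the parallel frame of AdS. Its connection form $A^0$ on $S$ is $O(\varepsilon)$ in $C^{s+1}$.

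On $\partial S$ we have $\nabla\Omega=-\partial_\chi$, so $D_{\partial_\chi}Z=-I$ modulo $Z$. There we also have $\partial_\chi Z_0=-I_0$. Hence $K_{A^0(R)}=0$ on $\partial S$.

**The gauge condition.** Let $O_t$ be the rotation with $Z_0(t,p)=O_tZ_0(0,p)$. Let $\vartheta(t)$ be a cutoff equal to $1$ near $0$ and to $0$ for $t\ge1$. Put $A^\sharp=\vartheta(t)O_tA^0O_t^{-1}$, a one-form without $dt$ component. A solution with an adapted frame is *in radial gauge* if
$$A(R)=A^\sharp(R)\quad\text{everywhere},\qquad A(\partial_t)=0\quad\text{on }\{q=0\}. \tag{2.6}$$
In this gauge $\theta\partial_\chi=\partial_\chi$ on the boundary. So $\partial_\chi$ is the $g$-normal of the boundary, and every slice $\{t=\text{const}\}$ meets the boundary orthogonally.

For a two-form $U$, let $\mathcal PU$ be the one-form with components
$$(\mathcal PU)_t=\int_0^1q^iU_{it}(t,\tau q)\,d\tau,\qquad(\mathcal PU)_j=\int_0^1\tau q^iU_{ij}(t,\tau q)\,d\tau.$$
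This operator is bounded for each norm $|\cdot|_l$ and commutes with $z^*$. By (2.6), the homotopy formula for the retraction onto the axis reads $A-A^\sharp=\mathcal Pd(A-A^\sharp)$. That is,
$$A=A^\sharp+\mathcal P\big(\theta^*F-\tfrac12[A\wedge A]-dA^\sharp\big). \tag{2.7}$$
If $|A|_0+|F|_0\le\delta_0$, it follows by induction on $l$ that
$$|A|_l\le C_l\big(|F|_l+|A^\sharp|_{l+1}\big), \tag{2.8}$$
where $C_l$ depends on $l$ and on a bound for the parenthesis. Indeed, when all $l$ derivatives fall on one factor $A$ in (2.7), the coefficient is $O(\delta_0)$ uniformly in $l$, and the term is absorbed.

**Lemma 2.3.** *For $\varepsilon$ small, the data are induced by a solution in radial gauge on some $[0,T)\times S$, and*
$$|A(0)|_0+\sum_{j\le s}|F_j(0)|_0\lesssim\varepsilon. \tag{2.9}$$
*If $T<\infty$, $|A|_0\le\delta_0$, and each $|A|_l$ is bounded on $[0,T)$, then the solution extends in radial gauge beyond $T$.*

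*Proof.* We first describe a transport equation in a reflecting solution $M$. Let $\Gamma(\tau)$ be a curve in $\mathbb R\times S$, and let $\xi(\tau)\in\mathfrak g$. We look for a curve $\bar\Gamma$ in $M$ and a frame $e$ along it such that
$$D_\tau e=e\xi,\qquad eZ_0(\Gamma)=\lambda Z\quad\text{for some }\lambda>0.$$
The second condition is propagated exactly when
$$\lambda D_{\bar\Gamma'}Z=e\big(dZ_0(\Gamma')+\xi Z_0\big)\mod Z. \tag{2.10}$$
Since $DZ:TM\to Z^\perp/\mathbb RZ$ is an isomorphism, (2.10) determines $\bar\Gamma'$. We obtain a smooth ordinary differential equation, which we solve after extending $g$ smoothly across $\partial M$. It propagates the relation $eI_0=I$, and then $\lambda\Omega(\bar\Gamma)=x(\Gamma)$. So $\bar\Gamma$ reaches the boundary exactly when $\Gamma$ does.

Starting from the initial frame at the pole, we solve this equation along the axis with $\xi=0$. We then solve it along the rays $\Gamma(\tau)=(t,\tau q)$ with $\xi=A^\sharp(\Gamma')$. At $t=0$ we recover the initial slice and its frame, by uniqueness. For small $t$ we therefore get a smooth map $\Phi$ into $M$ and a frame of $\Phi^*\mathcal T$ satisfying (2.6). By (2.10), $\theta$ represents $d\Phi$ in this frame. Thus (2.7) holds, with $F$ equal to $\mathcal F$ read in the frame, whether or not $\theta$ is invertible.

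At $t=0$, both $F$ and the spatial part of $A$ are $O(\varepsilon)$ in $C^s(S)$. The $dt$ component of (2.7) is then an affine equation for $A(\partial_t)$ with $O(\varepsilon)$ coefficients. Hence $A(\partial_t)=O(\varepsilon)$ in $C^s(S)$. So $\Phi$ is a local diffeomorphism near $t=0$, and $(\lambda^2\Phi^*g,x)$ is the required solution.

By Lemma 2.1, equations (2.3) express $\partial_tF$ through $A$, $F$ and the spatial derivatives of $F$. Equation (2.7) bounds $\partial_t^lA$ in $C^{s-l}(S)$ in terms of the time derivatives of $F$ of order at most $l$. Using these two facts alternately gives $|A(0)|_s+|F(0)|_s\lesssim\varepsilon$, hence (2.9).

Under the last assumptions, $A$ and $g$ extend smoothly to $t=T$. So does $e$, because $D_te=eA(\partial_t)$. The slice $t=T$ is spacelike and orthogonal to the boundary, so its data are admissible. By existence and uniqueness in Theorem 1.1, the spacetime extends beyond it. We repeat the construction of $\Phi$ in the extension. It gives the identity for $t\le T$, and hence a local diffeomorphism up to a slightly later time. ∎

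## 3 Transparency and comparison with the free flow

In this section we work on the whole cylinder $\mathbb R\times\mathbb S^3$. Forms take values in a fixed Euclidean space, on which the differential operators act componentwise.

### 3.1 Spectral decomposition

We identify a two-form $U=E\wedge dt+\star H$ with the pair $(E,H)$ of one-forms on $\mathbb S^3$, where $\star$ is the spatial Hodge star. The equations $dU=d{*U}=0$ become
$$(\partial_t+i\mathcal H)U=0,\qquad\operatorname{div}E=\operatorname{div}H=0,$$
with $-i\mathcal H(E,H)=(\operatorname{curl}H,-\operatorname{curl}E)$. We call their $L^2$ solutions *free waves*.

Let $\Lambda$ be the square root of the Hodge Laplacian on one-forms. It is invertible and has scalar principal symbol. We have
$$\mathcal H=\Lambda(\Pi_+-\Pi_-),\qquad\Pi_\pm=\tfrac12(\mathcal H^2\Lambda^{-2}\pm\mathcal H\Lambda^{-1}).$$
The $\Pi_\pm$ are orthogonal pseudodifferential projectors of order $0$ that commute with $\Lambda$. Their sum $\Pi$ projects onto divergence-free pairs.

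**Lemma 3.1.** *A free wave $V$ with $r^*V=-V$ satisfies $z^*V=-V$.*

*Proof.* On divergence-free one-forms, the eigenvalues of $\Lambda$ are the integers $n\ge2$. The eigenforms are restrictions of one-forms on $\mathbb R^4$ whose coefficients are homogeneous polynomials of degree $n-1$ [12]. On the corresponding free waves, the antipodal map $p\mapsto-p$ and the translation $t\mapsto t+\pi$ both act by $(-1)^n$. Every free wave is thus invariant under $(t,p)\mapsto(t+\pi,-p)$. This map is $z\circ r$. ∎

### 3.2 A commutator estimate

Let $\Psi^l$ denote the classical pseudodifferential operators of order $l$ on $\mathbb S^3$. We use two standard results. The first is the Calderón–Coifman–Meyer estimate [26, Section 3.6]:
$$\|[P,f]\|_{L^2\to L^2}\le C_P\|f\|_{\rm Lip},\qquad P\in\Psi^1. \tag{3.1}$$
It holds for scalar $f$, and also for matrix-valued $f$ if $P$ has scalar principal symbol. Here $\|f\|_{\rm Lip}$ includes the supremum norm, and $C_P$ denotes a constant controlled by finitely many seminorms of $P$.

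The second is Egorov's theorem [25, Chapter VIII]. Conjugation by $e^{i\tau\Lambda}$, $|\tau|\le2\pi$, acts boundedly on the operators in $\Psi^1$ with scalar principal symbol.

Let $\mathcal W$ be the Banach algebra of functions $f(p)=\int_{\mathbb R^4}e^{i\zeta\cdot p}\,d\mathfrak m(\zeta)$ on $\mathbb S^3$, normed by the infimum of $\int(1+|\zeta|)\,d|\mathfrak m|$. This norm controls the Lipschitz norm.

**Lemma 3.2.** (a) *Let $a$ be a Lipschitz field of matrices and $a_\tau=e^{i\tau\Lambda}ae^{-i\tau\Lambda}$, $|\tau|\le2\pi$. If $f\in\mathcal W$ and $P\in\Psi^1$ has scalar principal symbol, then*
$$\|[a_\tau,fP]\|_{L^2\to L^2}\le C_P\|a\|_{\rm Lip}\|f\|_{\mathcal W}.$$

(b) *A function that is $C^1$ on $\mathbb S^3$ and $C^7$ on each closed hemisphere belongs to $\mathcal W$. Its norm is controlled by the two $C^7$ norms.*

*Proof.* (a) Assume $\|a\|_{\rm Lip}\le1$. By Egorov's theorem and (3.1), $[a_\tau,P]$ is bounded. The same holds with $p_jP$ in place of $P$, where $p_j$ is a coordinate of $\mathbb R^4$. Hence $X=a_\tau P$ has bounded commutators
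$$[X,p_j]=a_\tau[P,p_j]+[a_\tau,p_jP]-p_j[a_\tau,P].$$
On $H^1$ we have
$$e^{-i\zeta\cdot p}Xe^{i\zeta\cdot p}-X=i\int_0^1e^{-iu\zeta\cdot p}[X,\zeta\cdot p]\,e^{iu\zeta\cdot p}\,du.$$
So $\|[X,e^{i\zeta\cdot p}]\|\le C_P|\zeta|$, and therefore $\|[X,f]\|\le C_P\|f\|_{\mathcal W}$. We conclude by writing
$$[a_\tau,fP]=[X,f]-a_\tau[P,f]+f[a_\tau,P].$$

(b) Localize to charts given by three of the four coordinates $p_j$, one of them being $x$ near the equator. Consider a derivative of a localized piece, of order at most $3$ in $x$ and at most $4$ in the other two variables. It is a finite measure. The Fourier transform is thus $O(\langle\zeta_x\rangle^{-3}\langle\zeta'\rangle^{-4})$, which is integrable against $1+|\zeta|$ on $\mathbb R^3$. The same bound holds for the pieces supported away from the equator. ∎

### 3.3 Comparison with free waves

Fix a time-independent global orthonormal frame $v_0=\partial_t,v_1,v_2,v_3$ for $g_0$, with dual frame $\omega^l$. From now on $\nabla$ is the connection of $g_0$. For a real field $b$ of endomorphisms of the tangent bundle, set
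$$d_bU=\sum_l\omega^l\wedge\nabla_{(1-b)v_l}U.$$
A solution of the perturbed Maxwell system need not be close to a free wave in $L^2$, because high frequencies go out of phase. Part iii below says that quadratic quantities do not detect this.

**Proposition 3.3.** *Let $\delta$ be small. Suppose that on $[t_0,t_0+2\pi]$ the components of $b$ and a Lipschitz two-form $U$ satisfy*
$$\|b(t)\|_{\mathcal W}+\|\partial_tb(t)\|_{L^\infty}\le\delta,\qquad\|U(t)\|\le\mu,\qquad\|d_bU(t)\|+\|d_b{*U}(t)\|\le\delta\mu.$$
*Let $V$ be the free wave with $V(t_0)=\Pi U(t_0)$, and let $J$ be a subinterval.*

**i.** *We have $\|(1-\Pi)U\|\lesssim\delta\mu$. If in addition $\|U(t)\|_{H^1}\le\mu$, then $\|U-V\|\lesssim\delta\mu$.*

**ii.** *For every $f$,*
$$\Big|\int_J\langle f,U-V\rangle\,dt\Big|\lesssim\delta\mu\,\sup_J\big(\|f\|+\|\partial_tf\|\big).$$

**iii.** *For every Lipschitz field of matrices $a$ on $J\times\mathbb S^3$,*
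$$\Big|\int_J\big(\langle aU,U\rangle-\langle aV,V\rangle\big)\,dt\Big|\lesssim\delta\mu^2\|a\|_{\rm Lip}.$$

*Proof.* **Step 1: weak estimates.** Let $\sigma(\zeta)$ be the real symmetric matrix with $[\partial_t+i\mathcal H,f]=\sigma(df)$. For $\zeta=(\zeta_0,\zeta')$, its eigenvalues are $\zeta_0$ and $\zeta_0\pm|\zeta'|$, each of them double.

The $dt$ components of $d_bU$ and $d_b{*U}$ form a system with symbol $\sigma(\zeta\circ(1-b))$. Solving it for $\partial_tU$ gives
$$\|(\partial_t+i\mathcal H_b)U\|\lesssim\delta\mu. \tag{3.2}$$
Here $\mathcal H_b$ is a spatial first-order differential operator with coefficients analytic in $b$, and $\mathcal H_0=\mathcal H$. Lipschitz functions act boundedly on $H^{-1}$, so
$$\|(\partial_t+i\mathcal H)U\|_{H^{-1}}\lesssim\delta\mu,\qquad\|\partial U\|_{H^{-1}}\lesssim\mu. \tag{3.3}$$
The remaining components of $d_bU$ and $d_b{*U}$ now show that $\operatorname{div}E$ and $\operatorname{div}H$ are $O(\delta\mu)$ in $H^{-1}$. Hence $\|(1-\Pi)U\|\lesssim\delta\mu$. If $\|U\|_{H^1}\le\mu$, then (3.3) holds in $L^2$, and Duhamel's formula completes the proof of i.

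In general, put $\varphi_\pm=\Lambda^{-1}\Pi_\pm(U-V)$. By (3.3) and Duhamel's formula,
$$\|\varphi_\pm\|+\|(\partial_t\pm i\Lambda)\varphi_\pm\|\lesssim\delta\mu,\qquad\|\varphi_\pm\|_{H^1}\lesssim\mu. \tag{3.4}$$
Thus $U-V=i\partial_t(\varphi_+-\varphi_-)+O(\delta\mu)$ in $L^2$. An integration by parts in time gives ii.

**Step 2: opposite branches.** To prove iii, we may assume $\|a\|_{\rm Lip}\le1$ and replace $U$ by $\Pi_+U+\Pi_-U$. We have
$$\langle a\Pi_+U,\Pi_-U\rangle-\langle a\Pi_+V,\Pi_-V\rangle=\langle a\Lambda\varphi_+,\Pi_-U\rangle+\langle a\Pi_+V,\Lambda\varphi_-\rangle.$$
By (3.3), (3.4) and the boundedness of $[\Lambda,a]$,
$$\frac d{dt}\langle a\varphi_+,\Pi_-U\rangle=-2i\langle a\Lambda\varphi_+,\Pi_-U\rangle+O(\delta\mu^2).$$
In this computation the $H^{-1}$ error in (3.3) is paired with $a\varphi_+\in H^1$. The quantity being differentiated is itself $O(\delta\mu^2)$. Hence $\int_J\langle a\Lambda\varphi_+,\Pi_-U\rangle\,dt=O(\delta\mu^2)$. The second term, and the terms with the signs exchanged, are treated in the same way.

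**Step 3: equal branches.** We treat the sign $+$; the other is identical. A number $\lambda$ is an eigenvalue of the principal symbol $h(b,\zeta')$ of $\mathcal H_b$ when the covector $(-\lambda,\zeta')\circ(1-b)$ is null or annihilates $\partial_t$. For small $b$ this gives three distinct real eigenvalues, each with a two-dimensional eigenspace. So $h$ is diagonalizable.

Let $\lambda_+$ be the eigenvalue close to $|\zeta'|$, and let $\pi_+$ be its spectral projector. Both are analytic in $b$:
$$\lambda_+=\sum_\alpha b^\alpha\lambda_\alpha(\zeta'),\qquad\pi_+=\sum_\alpha b^\alpha\pi_\alpha(\zeta').$$
The $\lambda_\alpha$ are real scalar symbols of degree $1$, and the $\pi_\alpha$ have degree $0$. By Cauchy's estimates, their seminorms grow at most geometrically in $|\alpha|$. With a fixed quantization, define
$$G=\sum_{\alpha\ne0}b^\alpha\mathrm{Op}(\lambda_\alpha),\qquad\Pi_+^b=\Pi_++\sum_{\alpha\ne0}b^\alpha\mathrm{Op}(\pi_\alpha).$$
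Since $\|b^\alpha\|_{\mathcal W}\le\delta^{|\alpha|}$, estimate (3.1) and Lemma 3.2 give, in operator norm on $L^2$,
$$\|\Pi_+^b-\Pi_+\|+\|\partial_t\Pi_+^b\|+\|G-G^*\|+\|[a_\tau,G]\|\lesssim\delta. \tag{3.5}$$
In the last term, $a$ is frozen at an arbitrary time. We also claim that
$$\|\Pi_+^b\mathcal H_b-(\Lambda+G)\Pi_+^b\|\lesssim\delta. \tag{3.6}$$
To see this, expand in powers of $b$ and move these powers to the left. The errors have the form $[P,b^\alpha]P'$, where the orders of $P,P'$ are $(1,0)$ or $(0,1)$. They are bounded by (3.1); in the second case, use $[P,f]P'=[PP',f]-P[P',f]$. The remaining coefficient of each $b^\alpha$ has order $0$, because $\pi_+h=\lambda_+\pi_+$. For $\alpha=0$ it vanishes, because $\Pi_+\mathcal H=\Lambda\Pi_+$. Summing the series proves (3.6).

By (3.2), (3.5) and (3.6), the function $w=\Pi_+^bU$ satisfies
$$\|w-\Pi_+U\|+\|(\partial_t+i\Lambda+iG)w\|\lesssim\delta\mu.$$
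Fix $t_1\in J$ and freeze $a$ at time $t_1$. Then
$$\frac d{dt}\langle a_{t_1-t}w,w\rangle=-i\big\langle(a_{t_1-t}G-G^*a_{t_1-t})w,w\big\rangle+O(\delta\mu^2)=O(\delta\mu^2)$$
by (3.5). The computation is legitimate because $w(t)\in H^1$. We integrate from $t_0$ to $t_1$ and use $e^{-i(t_1-t_0)\Lambda}\Pi_+U(t_0)=\Pi_+V(t_1)$. This yields
$$\langle a\Pi_+U,\Pi_+U\rangle(t_1)=\langle a\Pi_+V,\Pi_+V\rangle(t_1)+O(\delta\mu^2).$$
Together with Step 2, this proves iii. ∎

## 4 Energy estimates

Let $\eta\ge\varepsilon$ be small. In Sections 4.1–4.3 we consider a solution in radial gauge that satisfies, on $[0,T]$,
$$|A|_0+\sum_{j\le s-2}|F_j|_0\le\delta_0,\qquad\sum_{j\le s}\|F_j\|^2\le\eta^2. \tag{4.1}$$
Constants are independent of $\eta$, $\varepsilon$ and $T$. Norms and scalar products are taken on $S$.

### 4.1 Pointwise bounds and the energy identity

At each point, the 1-jet of a two-form $U$ is determined by $(U,\mathbb LU,dU,d{*U})$. In the interior, the $K_\xi$ span all directions. At the boundary they give the tangential derivatives. The normal derivative is then given by $dU$ and $d{*U}$, because $U\mapsto(dx\wedge U,dx\wedge*U)$ is injective, $dx$ being non-null.

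This injectivity persists for small $B$. The threshold does not depend on the representation, since the principal parts do not. So there is a matrix $\mathcal M$, smooth in its arguments and periodic in $t$, such that for every two-form $U$,
$$\partial U=\mathcal M(t,p,B)\,(U,\mathcal DU,\hat DU,\hat D{*U}). \tag{4.2}$$

**Lemma 4.1.** *Under (4.1),*
$$\sum_{j\le s-1}\|\partial F_j\|+\sum_{j\le s-2}|F_j|_{s-2-j}+|A|_{s-2}+|B|_{s-2}\lesssim\eta. \tag{4.3}$$

*Proof.* In each product in (2.5), the factor with the lower index is bounded by (4.1). Hence (4.2) gives $|\partial F_j|\lesssim\sum_{i\le j+1}|F_i|$ pointwise, for $j\le s-1$. So $F_j$ is $O(\eta)$ in $H^1\subset L^6$ for $j\le s-1$, and then in $W^{1,6}\subset L^\infty$ for $j\le s-2$.

Suppose that $|F_j|_l\lesssim\eta$ whenever $j+l\le s-2$. Then (2.8) gives $|A|_l+|B|_l\lesssim\eta$. Differentiating (4.2) $l$ times gives $|F_j|_{l+1}\lesssim\eta$ whenever $j+l+1\le s-2$. We conclude by induction on $l$. ∎

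By Lemma 2.1, the evolution part of (2.5) reads
$$(\partial_t+i\mathcal H)F_j=\mathcal N_j:=\sigma(B^\beta)\nabla_{K_\beta}F_j+\ell_j(B)F_j+\sum_{i+i'=j-1}C_{ii'}(F_i,F_{i'}). \tag{4.4}$$
Here $\ell_j$ is pointwise linear and the $C_{ii'}$ are pointwise bilinear.

As an operator on two-forms, $\partial_t+i\mathcal H$ is a combination of $dt\wedge{*d*}$ and $\iota_{\partial_t}d$. Every term in (4.4) thus contains an even number of Hodge stars and does not depend on the orientation. It follows that all the operations in (4.4) commute with $z^*$. Those in the first two terms of $\mathcal N_j$ likewise commute with $r^*$.

Define
$$\mathcal E_j=\|F_j\|^2-\big\langle(K_\beta t)\,\sigma(B^\beta)F_j,F_j\big\rangle,\qquad\mathcal E=\sum_{j\le s}\mathcal E_j.$$
For $\delta_0$ small, $\frac12\|F_j\|^2\le\mathcal E_j\le2\|F_j\|^2$ for all $j$. We pair (4.4) with $2F_j$ and integrate by parts, using the symmetry of $\sigma$. There is no boundary term, because the tangential electric field of $F_j$ vanishes on the boundary and the $K_\beta$ are tangent to it. We obtain
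$$\frac{d\mathcal E_j}{dt}=\langle a_j[B]F_j,F_j\rangle+2\sum_{i+i'=j-1}\langle C_{ii'}(F_i,F_{i'}),F_j\rangle, \tag{4.5}$$
where
$$a_j[B]=2\ell_j(B)-\sigma(\nabla_{K_\beta}B^\beta)-(\operatorname{div}K_\beta)\,\sigma(B^\beta).$$
In particular, by Lemma 4.1,
$$|\mathcal E'|\lesssim\eta^3. \tag{4.6}$$

### 4.2 Approximate antiperiodicity

For $t\ge1$, we extend $B$ and $F_j$ to $\mathbb S^3$ by $r^*B=B$ and $r^*F_j=-F_j$.

**Lemma 4.2.** *Let $[t_0,t_0+2\pi]\subset[1,T]$ and $j\le s$. Then $b=B^\beta\otimes K_\beta$ and $U=F_j$ satisfy the assumptions of Proposition 3.3 with $\delta$ and $\mu$ constant multiples of $\eta$. Moreover $\|a_j[B]\|_{\rm Lip}\lesssim\eta$ on $[t_0,t_0+2\pi]\times\mathbb S^3$.*

*Proof.* The odd extension of $F_j$ is continuous, because its pullback to the boundary vanishes. For $t\ge1$ we have $A(R)=0$, so $\theta R=R$ and $B(R)=0$. Hence the even extension of $B$ is continuous as well. Both are piecewise smooth, hence Lipschitz. The tangential derivatives $\nabla_{K_\beta}B^\beta$ are also continuous across the equator. With (4.3), this gives the bound on $a_j[B]$.

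We now show that $b$ is $C^1$ across the equator, although $B$ need not be. By Lemma 2.1,
$$F=dB-B^\beta\wedge L_{K_\beta}B+\tfrac12[B\wedge B].$$
Contracting with $\partial_\chi$ and using $B(\partial_\chi)=0$, we get
$$L_{\partial_\chi}B=\iota_{\partial_\chi}F-B^\beta\,B([\partial_\chi,K_\beta]).$$
By the last identity in (2.2), the curvature term drops out of the derivative of $b$:
$$L_{\partial_\chi}b=B^\beta\otimes(1-b)[\partial_\chi,K_\beta].$$
Both sides change sign under $r$, so this formula holds on both sides of the equator. Its right-hand side is continuous, so $b$ is $C^1$. Since $s-2\ge7$, Lemma 3.2(b) and (4.3) give $\|b\|_{\mathcal W}+\|\partial_tb\|_{L^\infty}\lesssim\eta$.

Finally, $\hat D-d_b$ is an operator of order zero with coefficients $O(|B|)$. By (2.5) and (4.3), $d_bF_j$ and $d_b{*F_j}$ are $O(\eta^2)$ in $L^2(S)$. By symmetry the same holds in $L^2(\mathbb S^3)$. ∎

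Let $V_j$ be the free wave associated with $F_j$ in Proposition 3.3. It is odd under $r$, so $z^*V_j=-V_j$ by Lemma 3.1. Write $U^\natural=U+z^*U$. On $[t_0,t_0+\pi]$ we then have
$$F_j^\natural=(F_j-V_j)+z^*(F_j-V_j). \tag{4.7}$$

We need to pass from $L^2$ bounds on such combinations to pointwise bounds. By (2.4), (2.5) and (4.3), the quantities
$$dF_j,\qquad d{*F_j},\qquad\mathbb LF_j-F_{j+1}$$
are $O(\eta^2)$ in $L^2$ for $j\le s-1$, and in the norm $|\cdot|_{s-3-j}$ for $j\le s-3$. Let $\Delta_j=F_j\pm(z^n)^*F_j$, with a fixed sign and a fixed integer $n$. The operators $d$, $d*$ and $\mathbb L$ commute with $z^*$, up to a sign for $d*$. So the same bounds hold with $\Delta_j$ in place of $F_j$.

We apply (4.2) with $B=0$ to $\Delta_j$ and argue as in Lemma 4.1. For $s'\le s-1$ and $\kappa\ge\eta^2$, we obtain at each time
$$\sum_{j\le s'}\|\Delta_j\|\lesssim\kappa\quad\Longrightarrow\quad\sum_{j\le s'-1}\|\partial\Delta_j\|+\sum_{j\le s'-2}|\Delta_j|_{s'-2-j}\lesssim\kappa. \tag{4.8}$$
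Also, for $t\ge1$, (2.7) and (4.3) give
$$|A-\mathcal PF|_{s-2}+|B-\mathcal PF|_{s-2}\lesssim\eta^2. \tag{4.9}$$

**Lemma 4.3.** *If $[t_0,t_0+2\pi]\subset[1,T]$, then on $[t_0,t_0+\pi]$,*
$$\sum_{j\le s-1}\|F_j^\natural\|+\sum_{j\le s-2}\|\partial F_j^\natural\|+\sum_{j\le s-3}|F_j^\natural|_{s-3-j}+|B^\natural|_1\lesssim\eta^2.$$

*Proof.* For $j\le s-1$, $F_j$ is $O(\eta)$ in $H^1$. The first bound then follows from (4.7) and Proposition 3.3(i). The next two follow from (4.8) with $s'=s-1$. The last follows from (4.9), since $\mathcal P$ commutes with $z^*$. ∎

### 4.3 The energy over one period

**Proposition 4.4.** *If $[t_0,t_0+2\pi]\subset[1,T]$, then*
$$|\mathcal E(t_0+2\pi)-\mathcal E(t_0)|\lesssim\eta^4.$$

*Proof.* Fix $j\le s$, and write $U=F_j$, $V=V_j$, $a=a_j[B]$ and $J=[t_0,t_0+\pi]$. We integrate (4.5) over the period and use $z$ to map its second half onto $J$.

The first term of (4.5) contributes
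$$\int_J\langle a_j[B^\natural]z^*U,z^*U\rangle\,dt+\int_J\big(\langle aU,U\rangle-\langle az^*U,z^*U\rangle\big)\,dt.$$
The first integral is $O(\eta^4)$ by Lemma 4.3. In the second, each scalar product on $S$ is half of the one on $\mathbb S^3$. We apply Proposition 3.3(iii) on $J$ with the coefficient $a$, and on $J+\pi$ with the image of $a$ under $z$. By Lemma 4.2, this replaces $U$ by $V$ at a cost $O(\eta^4)$. The two terms then cancel, because $z^*V=-V$.

Each of the other terms of (4.5) contributes twice
$$\int_J\langle f,U^\natural\rangle\,dt+\int_J\langle z^*f-f,z^*U\rangle\,dt,\qquad f=C_{ii'}(F_i,F_{i'}).$$
The larger of the indices $i,i'$ is at most $s-1$, and the smaller is at most $(s-1)/2\le s-3$. Lemma 4.1 thus gives $\|f\|+\|\partial_tf\|\lesssim\eta^2$. By (4.7) and Proposition 3.3(ii), with $f$ extended by zero, the first integral is $O(\eta^4)$. For the second, we have
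$$z^*f-f=C_{ii'}(F_i^\natural,z^*F_{i'})-C_{ii'}(F_i,F_{i'}^\natural).$$
This is $O(\eta^3)$ in $L^2$ by Lemmas 4.1 and 4.3, the factor with the lower index being estimated in $L^\infty$. So the second integral is $O(\eta^4)$ as well. ∎

### 4.4 Proof of Theorem 1.2

By Lemma 2.3, there is a solution in radial gauge with $\mathcal E(0)\le C_0\varepsilon^2$, where $C_0\ge1$ depends only on $m$. Take a maximal extension of it, defined on $[0,T^*)$, and set $\eta^2=8C_0\varepsilon^2$. For $\varepsilon$ small, (4.1) holds strictly at $t=0$.

**The bootstrap.** Suppose that (4.1) holds on $[0,t]$. We use Proposition 4.4 on consecutive full periods starting at time $1$. We use (4.6) on the rest of the interval, whose length is at most $1+2\pi$. This gives
$$\sum_{j\le s}\|F_j(t)\|^2\le2\mathcal E(t)\le\tfrac14\eta^2+C(\eta^3+t\eta^4).$$
If $c$ and $\varepsilon_0$ are small, the right-hand side is at most $\eta^2/2$ for $t\le c/\varepsilon^2$. Lemma 4.1 improves the first inequality of (4.1) to $O(\eta)$. By continuity, (4.1) holds for all $t<T^*$ with $t\le c/\varepsilon^2$.

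**Parts i and ii.** Suppose that $T^*\le c/\varepsilon^2$. We claim that, for every $s'\ge s$, the norms $\|F_j\|$ with $j\le s'$ and $|F_j|_{s'-2-j}$ with $j\le s'-2$ are bounded on $[0,T^*)$. The bounds may depend on the solution.

The claim holds for $s'=s$. Assume it for $s'$. Then the products $C_{ii'}(F_i,F_{i'})$ with $i+i'=s'$ are bounded in $L^2$. By (4.5) and Gronwall's lemma, $\|F_{s'+1}\|$ is bounded. The proof of Lemma 4.1, with $s'+1$ in place of $s$, now gives the pointwise bounds. That proof needs smallness only of $|A|_0+|F|_0$, and boundedness of the lower factors in (2.5). The claim follows.

By (2.8), every $|A|_l$ is bounded on $[0,T^*)$. Lemma 2.3 then extends the solution beyond $T^*$, a contradiction. Hence $T^*>c/\varepsilon^2$, which proves i. Part ii follows from (2.1) and (4.3).

**Part iii.** Let $j\le s-2$ and $[t_0,t_0+2\pi]\subset[1,c/\varepsilon^2]$. The source $\mathcal N_j$ in (4.4) is quadratic and commutes with $z^*$. So Lemmas 4.1 and 4.3 give $\|\mathcal N_j-z^*\mathcal N_j\|\lesssim\eta^3$ on $[t_0,t_0+\pi]$. Let $V$ be any free wave that is odd under $r$. By (4.4) and Lemma 3.1,
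$$\big\langle F_j(t_0+2\pi)-F_j(t_0),V(t_0)\big\rangle=\int_{t_0}^{t_0+\pi}\langle\mathcal N_j-z^*\mathcal N_j,V\rangle\,dt=O(\eta^3\|V\|).$$
Since $V(t_0)$ is an arbitrary odd element of the range of $\Pi$, we get
$$\|\Pi F_j(t_0+2\pi)-\Pi F_j(t_0)\|\lesssim\eta^3.$$
We sum over $n$ periods and use $\|(1-\Pi)F_j\|\lesssim\eta^2$ at the two end times. This gives
$$\sum_{j\le s-2}\|F_j(t+2\pi n)-F_j(t)\|\lesssim\eta^2+n\eta^3.$$
By (4.8) with $s'=s-2$, the same bound holds for $|F(t+2\pi n)-F(t)|_{s-4}$. By (4.9) it holds for $A$. By (2.1) and the periodicity of the $K_\xi$, it holds for $g$. Since $s-4=m$, this is (1.5). ∎

## References

[1] S. Avis, C. Isham, D. Storey, Quantum field theory in anti-de Sitter space-time, *Phys. Rev. D* 18 (1978).

[2] T. Bailey, M. Eastwood, A. R. Gover, Thomas's structure bundle for conformal, projective and related structures, *Rocky Mountain J. Math.* 24 (1994).

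[3] P. Bizoń, A. Rostworowski, Weakly turbulent instability of anti-de Sitter spacetime, *Phys. Rev. Lett.* 107 (2011), 031102.

[4] A. Čap, A. R. Gover, Tractor calculi for parabolic geometries, *Trans. Amer. Math. Soc.* 354 (2002).

[5] P. Chruściel, E. Delay, Gluing constructions for asymptotically hyperbolic manifolds with constant scalar curvature, *Comm. Anal. Geom.* 17 (2009).

[6] S. Curry, A. R. Gover, An introduction to conformal geometry and tractor calculus, with a view to applications in general relativity, arXiv:1412.7559.

[7] M. Dafermos, G. Holzegel, Dynamic instability of solitons in 4+1 dimensional gravity with negative cosmological constant, unpublished (2006).

[8] J.-M. Delort, Quasi-linear perturbations of Hamiltonian Klein–Gordon equations on spheres, *Mem. Amer. Math. Soc.* 234 (2015).

[9] Ó. Dias, G. Horowitz, D. Marolf, J. Santos, On the nonlinear stability of asymptotically anti-de Sitter solutions, *Class. Quantum Grav.* 29 (2012), 235019.

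[10] Ó. Dias, G. Horowitz, J. Santos, Gravitational turbulent instability of anti-de Sitter space, *Class. Quantum Grav.* 29 (2012), 194002.

[11] Ó. Dias, J. Santos, AdS nonlinear instability: breaking spherical and axial symmetries, arXiv:1705.03065.

[12] G. Folland, Harmonic analysis of the de Rham complex on the sphere, *J. Reine Angew. Math.* 398 (1989).

[13] H. Friedrich, Einstein equations and conformal structure: existence of anti-de Sitter-type space-times, *J. Geom. Phys.* 17 (1995), 125–184.

[14] H. Friedrich, On the AdS stability problem, arXiv:1401.7172.

[15] A. R. Gover, Almost Einstein and Poincaré–Einstein manifolds in Riemannian signature, arXiv:0803.3510.

[16] D. Hunik-Kostyra, A. Rostworowski, AdS instability: resonant system for gravitational perturbations of AdS$_5$ in the cohomogeneity-two biaxial Bianchi IX ansatz, arXiv:2002.08393.

[17] J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, Long time solutions for a Burgers–Hilbert equation via a modified energy method, *Proc. Amer. Math. Soc.* 143 (2015).

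[18] J.-L. Joly, G. Métivier, J. Rauch, Transparent nonlinear geometric optics and Maxwell–Bloch equations, *J. Differential Equations* 166 (2000).

[19] C. Kehle, G. Moschidis, Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes, arXiv:2604.12118.

[20] D. Menon, V. Suneeta, Nonlinear perturbations of higher dimensional anti-de Sitter spacetime, arXiv:2006.05735.

[21] G. Moschidis, A proof of the instability of AdS for the Einstein–massless Vlasov system, *Invent. Math.* 231 (2023).

[22] A. Nützi, Perturbations of Minkowski spacetime with regular conformal compactification, preprint.

[23] M. Reiterer, E. Trubowitz, The graded Lie algebra of general relativity, preprint.

[24] J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[25] M. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.

[26] M. Taylor, *Pseudodifferential Operators and Nonlinear PDE*, Birkhäuser, 1991.

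[27] I-S. Yang, The missing top of AdS resonance structure, arXiv:1501.00998.

[28] *Linear perturbations of Anti-de Sitter with dissipative boundary conditions*, arXiv:2612.09801.
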